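\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand\C{{\mathbb C}}
\newcommand\PP{{\mathbb{CP}}}
\def\e{\epsilon}
\def\p{\partial}
\def\dbar{\overline{\partial}}
\def\vp{\varphi}
\def\Ric{{\rm Ric}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\begin{document}
\title[Uniformization of Hermitian manifolds]{Uniformization of complete noncompact Hermitian manifolds with positive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a complete noncompact Hermitian manifold whose Chern connection has positive holomorphic bisectional curvature, bounded curvature and bounded torsion is biholomorphic to $\C^n$. This is the Hermitian version of Yau's uniformization conjecture for bounded curvature and torsion, and a noncompact counterpart of Mori's theorem. Nothing is assumed on volume growth, topology or the existence of holomorphic functions. The proof uses no curvature flow. By a maximum principle on the space of holomorphic discs, we construct an entire curve which behaves like a line. We then identify the space of entire curves asymptotic to it both with the manifold and with $\C^n$.
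\end{abstract}
\maketitle

\section{Introduction}
Yau's uniformization conjecture asks whether a complete noncompact K\"ahler manifold with positive holomorphic bisectional curvature is biholomorphic to $\C^n$. For maximal volume growth, it was confirmed by Chau-Tam \cite{CT} when the curvature is bounded, and by Liu \cite{Liu-Uni} and Lee-Tam \cite{LT} in general. Datar-Pingali-Seshadri \cite{DPS} treated surfaces of positive sectional curvature. The full conjecture is the main result of a recent preprint.

\begin{thm}[OpenAI \cite{OA1}]\label{thm-Kahler}
A complete noncompact K\"ahler manifold with positive holomorphic bisectional curvature is biholomorphic to $\C^n$.
\end{thm}

In the compact case, the K\"ahler condition is superfluous. Mori's theorem \cite{Mori}, unlike that of Siu-Yau \cite{SY}, shows that every compact Hermitian manifold with positive bisectional curvature is $\PP^n$. Yu-Zhang \cite{YZ} raised the problem of carrying the noncompact theory over to Hermitian manifolds, and took a first step by extending Liu's three circle theorem \cite{Liu}. Our purpose is to prove the uniformization theorem in this setting.

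Let $(M,g)$ be a connected Hermitian manifold of complex dimension $n$. Denote its Chern connection by $D$, and the curvature and torsion of $D$ by $R$ and $\tau$. We say that $M$ has \emph{positive bisectional curvature}, or is positive in the sense of Griffiths, if
$$R(X,\bar X,Y,\bar Y)=\langle R(X,\bar X)Y,Y\rangle>0$$
for all nonzero $(1,0)$-vectors $X,Y$ at the same point. The main result is as follows.

\begin{thm}\label{thm-main}
Let $(M,g)$ be a complete noncompact Hermitian manifold with positive bisectional curvature. Suppose that $R$ and $\tau$ are bounded. Then $M$ is biholomorphic to $\C^n$.
\end{thm}

Together with Mori's theorem, this gives a classification.

\begin{cor}
A complex manifold carries a complete Hermitian metric with positive bisectional curvature and bounded curvature and torsion if and only if it is biholomorphic to $\PP^n$ or $\C^n$.
\end{cor}

The metrics $(1+|z|^2)^{-a}g_{\rm euc}$ on $\C^n$, with $0<a\le1$ and $n\ge2$, are non-K\"ahler examples. For $a=1$ the volume growth is linear. We do not know whether the bounds on $R$ and $\tau$ can be removed, so Theorem \ref{thm-main} contains Theorem \ref{thm-Kahler} only in the case of bounded curvature. Our proof does not use Theorem \ref{thm-Kahler}.

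The proof of Theorem \ref{thm-Kahler} rests on the plurisubharmonicity of Busemann functions, on $L^2$ estimates for complete K\"ahler metrics, and on the K\"ahler-Ricci flow. None of these is at hand here. For instance, $\PP^2$ minus a point is complex homogeneous, so it has a complete Hermitian metric with nonnegative bisectional curvature (see \cite{Us}), although its plurisubharmonic functions are constant. We follow Mori's strategy instead, with entire curves in place of rational curves.

Write $\Ric(X,\bar Y)={\rm tr}\,R(X,\bar Y)$ and $\Ric(X)=\Ric(X,\bar X)$. For a holomorphic map $\vp$ from a plane domain to $M$, let
$$\mu_\vp=\tfrac1\pi\Ric(\vp')\,dA$$
be the pull-back of the first Chern form. Its integral is called the \emph{mass} of $\vp$.

\begin{defn}
A \emph{line} in $M$ is a proper holomorphic map $\vp:\C\to M$ of finite mass with the following property. There are a holomorphic frame $s_1,\dots,s_n$ of $\vp^*TM$ and numbers $\alpha_1,\dots,\alpha_n\in(0,1]$ such that $\vp'$ is a constant linear combination of the $s_i$, and
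\begin{equation}\label{eq-line}
\Big|\sum c_is_i(z)\Big|=|z|^{o(1)}\|c\|_z,\qquad \|c\|_z:=\max_i|c_i||z|^{-\alpha_i},
\end{equation}
as $z\to\infty$, uniformly in $c\in\C^n$. We put $\alpha=\min\alpha_i$.
\end{defn}

The condition $\alpha_i\le1$ plays the role of minimality of the degree in Mori's theory.

\begin{thm}\label{thm-line}
Under the assumptions of Theorem \ref{thm-main}, $M$ contains a line.
\end{thm}

Extremal holomorphic discs have recently been used on compact manifolds. Du-Guo-Xie \cite{DGX} constructed rational curves on Fano manifolds by deforming discs along frames that are unitary on the boundary (compare Berndtsson-Rosay \cite{BR}). The second variation at an extremal disc in such a frame appears in \cite{OA2} and \cite{LSWZ}. We use the same mechanism. The new difficulty is that the interior of a disc may escape to infinity in $M$ while its boundary hardly moves. We prevent this by penalizing the Green energy of $\mu_\vp$, whose Levi form is bounded above by boundary terms (see Theorem \ref{thm-max}).

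The second ingredient says that a line has a thick holomorphic tubular neighborhood at infinity.

\begin{thm}\label{thm-tube}
Under the assumptions of Theorem \ref{thm-main}, let $\vp$ be a line and $0<\eta<\alpha$. Then, for some $\rho>0$, there is a holomorphic map
$$F_\eta:\mathcal U_\eta=\{(z,f)\in\C\times\C^n\ |\ |z|>\rho,\ \|f\|_z<|z|^{-\eta}\}\to M$$
such that $F_\eta(z,0)=\vp(z)$ and, at every point of $\mathcal U_\eta$,
\begin{equation}\label{eq-tube}
|z|^{-\eta}\|c\|_z\le|\p_fF_\eta\cdot c|\le|z|^{\eta}\|c\|_z\qquad(c\in\C^n).
\end{equation}
\end{thm}

Because $\alpha_i\le1$, an entire curve asymptotic to $\vp$ at a polynomial rate has a limit in $\C^n$ in the coordinates $f$. We show that such a curve is determined by its value at $z=0$, and also by this limit. The correspondence between the two is the biholomorphism of Theorem \ref{thm-main}.

The paper has five further sections. Section 2 collects preliminaries on holomorphic discs. Section 3 contains the maximum principle. Theorems \ref{thm-line}, \ref{thm-tube} and \ref{thm-main} are proved in Sections 4, 5 and 6 respectively.

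\section{Preliminaries on holomorphic discs in Hermitian manifolds}
From now on $(M,g)$ satisfies the assumptions of Theorem \ref{thm-main}. We write $\Delta(w,r)$ for a disc in $\C$, $\Delta_r=\Delta(0,r)$ and $\Delta=\Delta_1$. We normalize $dd^c\log|z|^2=\delta_0$, and $\exp$ is the exponential map of $D$.

We first need uniform charts, which need not be injective. The proof is modelled on harmonic radius arguments such as \cite{An}.

\begin{lem}\label{lem-chart}
There are $r_0,C>0$ such that every $x\in M$ is the center of a holomorphic map $\chi:\{w\in\C^n\ |\ |w|<r_0\}\to M$ with $\frac14g_{\rm euc}\le\chi^*g\le4g_{\rm euc}$ and $\|\chi^*g\|_{C^{1,1/2}}\le C$.
\end{lem}
\begin{proof}
Call a holomorphic map on the ball of radius $r\le1$ an $r$-chart if it satisfies the two-sided bound. In an $r$-chart, the matrix $H$ of $g$ satisfies $\sum_k\p_{\bar k}(H^{-1}\p_kH)=O(1)$. By \cite[Proposition 1]{BS}, this and the bounds on $H^{\pm1}$ give interior $C^{1,1/2}$ estimates at scale $r$. So it suffices to bound from below the supremum $r(x)$ of the radii of charts at $x$.

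We claim that, for small $s$, if all points of $B_x(100s)$ have $s$-charts, then $x$ has a $4s$-chart. Rescale so that $s=1$ and $|R|+|\tau|=o(1)$. Jacobi fields satisfy $D_tJ=Y+\tau(\gamma',J)$ and $D_tY=R(\gamma',J)\gamma'$. Hence $d\exp_x$ is $o(1)$-close to parallel transport on the ball of radius $50$ in $T_xM$. Pull back the Hermitian structure and lift the charts to this ball, where they are injective on a definite smaller ball. The linear coordinates $w$ are almost isometric and $|\dbar w|=o(1)$. So, in each chart, $w$ is close in $W^{1,p}_{\rm loc}$, $p>2n$, to a holomorphic map. This map is almost isometric because $H$ is equicontinuous. Patching these maps gives almost isometric coordinates $\tilde w$ with $\dbar\tilde w=o(1)$ in $C^2$. Then $|\tilde w|^2$ is uniformly strictly plurisubharmonic. H\"ormander's estimate on $\{|\tilde w|<20\}$ gives a holomorphic map that is $C^1$-close to $\tilde w$ on $\{|\tilde w|<10\}$. Its inverse yields a $4$-chart.

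By the claim, if $r(x)$ is small, then $r(x_1)\le r(x)/2$ for some $x_1\in B_x(50r(x))$. Iterating gives a convergent sequence along which $r\to0$, which is impossible.
\end{proof}

Let $\kappa(x)>0$ be the least bisectional curvature at $x$, and let $\nu_\vp=\frac1\pi\kappa(\vp)|\vp'|^2dA$. For a holomorphic section $p\not\equiv0$ of $\vp^*T^*M$ and a holomorphic frame $A$ of $\vp^*TM$,
\begin{equation}\label{eq-basic}
dd^c\log|p|^2\ge\nu_\vp,\quad -dd^c\log|\det A|^2=\mu_\vp,\quad \nu_\vp\le\mu_\vp\le C|\vp'|^2dA.
\end{equation}
The Cauchy-Schwarz inequality for the forms $R(\cdot,\cdot,Z,\bar Z)$ gives
\begin{equation}\label{eq-CS}
\|R(X,\bar Y)\|\le2\,\Ric(X)^{1/2}\Ric(Y)^{1/2}.
\end{equation}

Let $\vp$ be holomorphic near a closed disc, and let $G\ge0$ be the Green potential of $\mu_\vp$. That is, $dd^cG=-\mu_\vp$ and $G=0$ on the boundary. By the Wiener-Masani factorization \cite{WM}, $\vp^*TM$ has a holomorphic frame $A$, smooth on the closed disc and unitary on the boundary. We call it a \emph{boundary-unitary frame}. By \eqref{eq-basic}, $\|A^{-1}\|\le1$ and $|\det A|^2=e^G$. So
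\begin{equation}\label{eq-frame}
|c|\le|Ac|\le e^{G/2}|c|\quad(c\in\C^n),\qquad\|A\|^2\ge e^{G/n}.
\end{equation}

The first three parts of the next lemma are local forms of standard facts (compare \cite[Chapter 4]{MS}).

\begin{lem}\label{lem-compact}
\begin{enumerate}
\item Let $K\subset M$ be compact and $\delta>0$. There is $\e_0>0$ with the following property. Let $(W,W')$ be $(\overline\Delta_r,\Delta_{2r})$ or $(\{r'\le|z|\le r\},\{r'/2<|z|<2r\})$. If $\nu_\vp(W')<\e_0$ and $\vp(W)$ meets $K$, then ${\rm diam}\,\vp(W)<\delta$.
\item A holomorphic map of finite mass on a punctured disc extends over the puncture if it is bounded along some sequence tending to it.
\item Let $\vp_j:\Delta\to M$ have bounded mass, and let $z_j\to w\in\Delta$ with $\vp_j(z_j)$ convergent. Suppose no subsequence converges uniformly near $w$. Then, along a subsequence, there are $w_j\to w$ and $\lambda_j\to0$ such that $\vp_j(w_j+\lambda_jz)$ converges near $z=0$ to a nonconstant map.
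\item Let $\vp_j$ be holomorphic near $\overline\Delta$ and converge uniformly near $\p\Delta$. Suppose $\mu_{\vp_j}$ converges weakly to a finite measure $\mu$. Then a subsequence converges locally uniformly off the finite set $\{w\ |\ \mu(\{w\})\ge1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Over a compact part of $M$, $\nu_\vp$ dominates a multiple of the area. So, by Bishop's theorem \cite{Bi}, the graphs of maps with bounded $\nu$ subconverge to an analytic curve.

(1) If $\nu\to0$, the limit curve is horizontal. This gives the case of discs. For annuli, it follows that each circle whose image comes near $K$ has an image of small diameter. Lelong's lower bound for the area then gives the conclusion. Part (2) follows from (1).

(3) By Montel's theorem, the limit curve has a component in $\{w\}\times M$. Near a generic point of it, the graphs are branched covers of bounded degree of a disc in that component. They are planar, so the number of branch points is bounded. Along a subsequence, there is thus a fixed disc with univalent maps $g_j:\Delta\to\Delta$ such that $g_j\to w$ and $\vp_j\circ g_j$ tends to an embedding. By Koebe's theorem, we can take $w_j=g_j(0)$ and $\lambda_j=|g_j'(0)|$.

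(4) Since $A_j^{-1}\vp_j'$ is holomorphic, \eqref{eq-frame} gives $|\vp_j'|\le Ce^{G_j/2}$. Near a point with $\mu(\{w\})<1$, Jensen's inequality bounds $e^{G_j}$ in $L^q$ for some $q>1$. So the $\vp_j$ are equicontinuous there, and we conclude by the completeness of $M$.
\end{proof}

Strict positivity will often be used through the following lemma.

\begin{lem}\label{lem-OT}
Let $\vp$ be defined on a disc or on $\C$, and let $0<\e<1/4$. Let $0\le\sigma\le\nu_\vp$ be a smooth compactly supported measure of mass $2\e$, and $U(z)=\int\log|z-w|^2d\sigma(w)$. Let $h$ be subharmonic, $r>0$ and $v\in T_{\vp(z_0)}M$. Then there is a holomorphic section $s$ of $\vp^*TM$ with $s(z_0)=v$ and
\begin{equation}\label{eq-OT}
\int\frac{|s|^2e^{U-h}\,r^{2\e}}{(r^2+|z-z_0|^2)^{1+\e}}\,dA\le\frac C\e|v|^2e^{(U-h)(z_0)},
\end{equation}
where $C$ is an absolute constant.
\end{lem}
\begin{proof}
The metric $e^{U-h}\vp^*g$ has nonnegative curvature, and Griffiths and Nakano positivity agree on a curve. Extend $v$ over $\Delta(z_0,r)$ by the Ohsawa-Takegoshi theorem \cite{OT,De}. Then cut off, and solve the $\dbar$-equation with the additional weight $\log|z-z_0|^2+\e\log(r^2+|z-z_0|^2)$.
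\end{proof}

\section{Maximum principle on the space of holomorphic discs}
In this section, we obtain an almost maximum principle for functionals of discs with a fixed center.

The holomorphic maps $\Delta\to M$ of class $W^{1,4}$ form a complex Banach manifold. Its tangent vectors are the holomorphic $W^{1,4}$ sections of $\vp^*TM$ \cite[Theorem 1.1]{Fo}. On it we consider the smooth functions
$$T(\vp)=G(0)=\int_\Delta\log|z|^{-2}d\mu_\vp,\quad E(\vp)=\int_\Delta G\,d\mu_\vp,\quad P(\vp)=\int_\Delta|\vp'|^4dA.$$
The energy $E=\frac1\pi\int|G_{\bar z}|^2dA$ is invariant under the automorphisms $\mathsf m_b(z)=(z+b)/(1+\bar bz)$.

Let $s$ be a tangent vector at $\vp$ and $\beta\in\C$ with
\begin{equation}\label{eq-center}
s(0)+\beta\vp'(0)=0.
\end{equation}
The map $(\vp,b)\mapsto\vp(b)$ is a submersion. So there is a holomorphic curve $t\mapsto(\vp_t,b_t)$ through $(\vp,0)$ with tangent $(s,\beta)$ and $\vp_t(b_t)=\vp(0)$. For a functional $Q$, denote by $Q_1(s,\beta)$ and $Q_2(s,\beta)$ the derivatives $\p_t$ and $\p_t\p_{\bar t}$ of $Q(\vp_t\circ\mathsf m_{b_t})$ at $t=0$.

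\begin{lem}\label{lem-variation}
A disc $\vp$ of class $W^{1,4}$ has a boundary-unitary frame $A$ of class $W^{1,4}$. Let $s=Au$, where $u$ is a polynomial of degree at most $d$ with $\|u\|:=\sup_\Delta|u|\le1$. Suppose $|\beta|\le1$ and \eqref{eq-center} holds. Then
\begin{gather}
T_2(s,\beta)\le C\|u\|^2+2|\beta|\,|T_1(zs,0)|,\label{eq-T2}\\
E_2(s,\beta)\le C\mu_\vp(\Delta)\|u\|^2,\label{eq-E2}\\
|P_1(s,\beta)|\le C'(1+P),\qquad P_2(s,\beta)\le C'(1+P).\label{eq-P2}
\end{gather}
Here $C$ depends only on $M$, and $C'$ only on $M$, $d$ and upper bounds for $\mu_\vp(\Delta)$ and $E(\vp)$.
\end{lem}
\begin{proof}
Suppose first that $\vp$ is holomorphic near $\overline\Delta$. Apply the Moser-Trudinger inequality to the functions $G\circ\mathsf m_b$. It shows that the average of $e^{4G}$ over any hyperbolic unit disc is at most $C'$. The function $c=A^{-1}\vp'$ is holomorphic and $|c|\le|\vp'|\le e^{G/2}|c|$. The mean value inequality for $c$ on hyperbolic discs therefore gives
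\begin{equation}\label{eq-MT}
\int e^{2G}|\vp'|^4dA\le\int e^{4G}|c|^4dA\le C'P.
\end{equation}
Let $\theta=A^{-1}D_zA$. Since $A$ is unitary on $\p\Delta$, the matrix $z\theta$ is Hermitian there. This elliptic boundary condition for $\dbar$ has no kernel. Moreover, $|\dbar\theta|\le Ce^{G/2}|\vp'|\Ric(\vp')^{1/2}$. By Sobolev's and H\"older's inequalities,
\begin{equation}\label{eq-theta}
\|\theta\|_{L^4}\le C\|\dbar\theta\|_{L^{4/3}}\le C'P^{1/4}.
\end{equation}
For general $\vp$, apply this to $\vp(\lambda z)$ and let $\lambda\to1^-$. The Green potentials stay bounded because $\mu_\vp$ has an $L^2$ density. We obtain $A\in W^{1,4}$ satisfying \eqref{eq-frame}, \eqref{eq-MT} and \eqref{eq-theta}.

The section $\vp_t'$ is holomorphic in $t$ and the curvature is positive. So $\p_t\p_{\bar t}|\vp_t'|^4\le4|\vp'|^2|D_t\vp_t'|^2$. Also
$$|D_t\vp_t'|=|D_zs+\tau(s,\vp')|\le C'e^{G/2}(1+|\theta|+|\vp'|).$$
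Thus $\int|\vp'|^2|D_t\vp_t'|^2dA\le C'(1+P)$ by \eqref{eq-MT} and \eqref{eq-theta}. Composition with $\mathsf m_b$ only inserts a smooth weight in the integral $P$. This proves \eqref{eq-P2}.

Choose a holomorphic frame of $\det TM$ along the family, and let $e^{-\psi(t,z)}$ be its squared norm. Then $\psi_{t\bar t}=\Ric(s)$, $\psi_{t\bar z}=\Ric(s,\overline{\vp'})$ and $G=\mathcal H\psi-\psi$, where $\mathcal H$ is the harmonic extension of boundary values. We have $T(\vp_t\circ\mathsf m_{b_t})=G(t,b_t)$, and $\p_t\p_{\bar t}[\psi(t,b_t)]=0$ by \eqref{eq-center}. Writing $\langle\cdot\rangle$ for the mean over $\p\Delta$, we get
$$T_2(s,\beta)=\langle\Ric(s)\rangle+2\,{\rm Re}\big(\bar\beta\langle z\psi_t\rangle\big).$$
By Stokes' theorem and the Cauchy-Pompeiu formula,
$$\langle z\psi_t\rangle=\frac1\pi\int_\Delta\Ric(s,\overline{\vp'})\,dA=T_1(zs,0).$$
This proves \eqref{eq-T2}.

Finally,
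$$E_2=\frac2\pi\int|G_{t\bar z}|^2dA+2\int\big(\mathcal H\,\Ric(s)-\Ric(s)\big)d\mu_\vp.$$
Since $G_t$ vanishes on $\p\Delta$, $G_{t\bar z}$ is orthogonal to the antiholomorphic function $G_{t\bar z}+\psi_{t\bar z}$. So the first term is at most $\frac2\pi\int|\psi_{t\bar z}|^2dA\le2\int\Ric(s)d\mu_\vp$. The interior values of $s$ cancel, and $E_2\le2\int\mathcal H\,\Ric(s)\,d\mu_\vp$. This proves \eqref{eq-E2}.
\end{proof}

Fix $x\in M$ and consider discs with $\vp(0)=x$. Let $\Psi(\vp)\in[-\infty,\infty)$ depend only on the germ of $\vp$ at $0$. We assume that, for the uniform norm on small discs about $0$, $\Psi$ is continuous, and smooth where it is finite. Let $\dot\Psi(\vp)$ be the derivative of $\Psi(\vp(\lambda\,\cdot))$ with respect to $\log\lambda^2$ at $\lambda=1$.

\begin{thm}\label{thm-max}
Suppose that $S=\sup(\Psi-T)$ is finite and that $\dot\Psi$ is bounded above on $\{\Psi-T>S-1\}$. Then, for any $d$ and $\delta\in(0,1)$, there is a disc $\vp$ centered at $x$ such that
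\begin{enumerate}
\item $\Psi(\vp)-T(\vp)>S-\delta$ and $\mu_\vp(\Delta)\le\dot\Psi(\vp)$;
\item for all $s=Au$ and $\beta$ as in Lemma \ref{lem-variation},
$$\Psi_2(s,\beta)\le C\|u\|^2+\delta+C|\beta|\big(1+|\Psi_1(zs,0)|+|\Psi_2(zs,0)|\big),$$
where $C$ depends only on $M$.
\end{enumerate}
\end{thm}
\begin{proof}
For small $\delta_1,\delta_2>0$, consider
$$\Psi-T-\delta_1\log(1+E)-\delta_2\log(1+P).$$
Along a maximizing sequence $P$ is bounded, so a subsequence converges uniformly on $\overline\Delta$. By Fatou's lemma, the limit $\vp$ is a maximizer. It satisfies $\Psi-T>S-\delta$ when $\delta_1,\delta_2$ are small.

Replacing $\vp$ by $\vp(\lambda\,\cdot)$ with $\lambda<1$ does not increase $E$ or $P$, and the left derivative of $T$ in $\log\lambda^2$ is $\mu_\vp(\Delta)$. This gives (1). In particular, the mass is bounded independently of $\delta_1,\delta_2$. Fix $\delta_1\le1$ so that $\delta_1\mu_\vp(\Delta)\le1$. Then $E$ is bounded independently of $\delta_2$. So we can choose $\delta_2$ with $\delta_2C'\le\delta$, where $C'$ corresponds to the degree $d+1$.

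The first and second order conditions at $\vp$ now give
$$|T_1|\le|\Psi_1|+\frac{\delta_1|E_1|}{1+E}+\delta,\qquad\Psi_2+\frac{\delta_1|E_1|^2}{(1+E)^2}\le T_2+C\|u\|^2+\delta.$$
Apply both to $(zs,0)$ and use \eqref{eq-T2}. This bounds $|T_1(zs,0)|$ by $C+|\Psi_1(zs,0)|+|\Psi_2(zs,0)|$. The second inequality for $(s,\beta)$, together with \eqref{eq-T2}, then gives (2).
\end{proof}

\section{Existence of lines}
In this section, we prove Theorem \ref{thm-line}. A \emph{bubble of mass at most $a$} is a sequence of holomorphic maps $\vp_j:\Delta_{\rho_j}\to M$, with $\rho_j\to\infty$ and $\limsup\mu_{\vp_j}(\Delta_{\rho_j})\le a$, which converges near $0$ to a nonconstant map. A nonconstant entire curve of mass $a$ gives such a bubble.

\begin{lem}
There is a bubble of finite mass.
\end{lem}
\begin{proof}
Let $\Psi=N\log(1+|\vp'(0)|^2)$, so that $\dot\Psi\le N$. Suppose $\Psi-T$ is bounded above for every $N$. Theorem \ref{thm-max} with $s=zAc$ and $\beta=0$, together with \eqref{eq-frame}, gives discs with
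$$Ne^{T/n}\le N\|A(0)\|^2\le C(1+|\vp'(0)|^2)^2.$$
Letting $N\to\infty$, we get discs with $|\vp'(0)|\to\infty$ and $T\le C\log|\vp'(0)|$. If $\Psi-T$ is unbounded for some $N$, such discs exist trivially. Their mass on the disc of radius $|\vp'(0)|^{-1/2}$ is bounded. Rescale this disc to $\Delta$ and apply Lemma \ref{lem-compact}(3).
\end{proof}

Let $m\ge1$ be the least \emph{integer} for which there is a bubble of mass at most $m$.

\begin{lem}\label{lem-rational}
There is no rational curve of mass at most $m$ in $M$.
\end{lem}
\begin{proof}
Suppose there is one, through a point $o$. Let $Z$ be the union of all such curves through $o$. Any sequence of them can be reparametrized, by Lemma \ref{lem-compact}(3), to subconverge near $0$ to a nonconstant map. The limit measure on $\PP^1$ has no atom of size at least $1$. Otherwise we could move the atom to $\infty$ and get a bubble of mass at most $m-1$. So, by Lemma \ref{lem-compact}(4), a subsequence converges on all of $\PP^1$. Hence $Z$ is compact.

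On each of these curves $\vp^*TM$ is ample, so $H^1(\vp^*TM(-2))=0$. The deformations fixing $o$ therefore cover a neighborhood of any other point of the curve. Thus $Z\setminus\{o\}$ is open and closed in $M\setminus\{o\}$. Then $M=Z$ is compact, a contradiction.
\end{proof}

\begin{lem}\label{lem-curve}
There are a proper holomorphic map $\vp:\C\to M$ of mass at most $m$ and a holomorphic frame $s_1,\dots,s_n$ of $\vp^*TM$ such that
\begin{enumerate}
\item $\int|s_i|^2(1+|z|)^{-2}dA<\infty$, and $\vp'$ is a constant combination of the $s_i$;
\item the dual frame satisfies $|s_i^*|\le C_\e(1+|z|)^{1+\e}$ for every $\e>0$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: Extremal discs.} Take a bubble of mass at most $m$, with centers $x_j\to o$, and fix a coordinate ball $B$ about $o$. For a germ centered in $B$ with Taylor coefficients $c_k$, define $\ell$ by
$$\sum_{k\ge1}\frac{|c_k|^2}{k!}e^{-k\ell}=1,$$
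with $\ell=-\infty$ for constants. Then $\ell(\vp(\lambda\,\cdot))=\ell(\vp)+\log|\lambda|^2$. Along a holomorphic family, at a germ with $\ell=0$, implicit differentiation gives
\begin{equation}\label{eq-ell}
\ell_{t\bar t}\sum_{k\ge1}\frac{k|c_k|^2}{k!}=\sum_{k\ge1}\frac{|\p_tc_k-k\ell_tc_k|^2}{k!}.
\end{equation}

Let the radii of the bubble grow slowly enough, and rescale its discs to $\Delta$. We get discs centered at $x_j$ with $\ell=l_j\to\infty$ and $T\le ml_j+C$. Apply Theorem \ref{thm-max} at $x_j$ with $d=m+1$, $\delta=1/j$ and
$$\Psi=m\ell-l_j^{-3/2}(\ell-l_j)^2.$$
The resulting discs satisfy $\Psi-T\ge-C$. Since $T\ge0$, this forces $\rho_j:=e^{\ell/2}\to\infty$. Moreover,
\begin{equation}\label{eq-extremal}
T\le m\log\rho_j^2+C,\qquad\text{mass}\le\dot\Psi\le m+o(1).
\end{equation}
Rescale them to maps $\vp_j:\Delta_{\rho_j}\to M$ with $\ell(\vp_j)=0$, and write $\mu_j=\mu_{\vp_j}$. We pass to subsequences freely.

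\emph{Step 2: Convergence near $0$.} Take $\e_0$ from Lemma \ref{lem-compact}(1), for a small neighborhood $K$ of $o$ and with $\delta$ so small that the images in question lie in $B$. Suppose there are $r_j\to0$ with $\mu_j(\Delta_{r_j})=\e_0/2$. The maps $\vp_j(r_jz)$ send $\Delta_{1/2}$ into $B$, and their Taylor coefficients of positive order tend to $0$. By Lemma \ref{lem-compact}(1) and Vitali's theorem, they converge to the constant $o$ off a finite set of atoms of the limit measure. This set is not empty. Let it be contained in $\Delta_\lambda$.

Let $\psi$ be a bounded potential of the first Chern form on $B$. Whenever $\vp_j(\p\Delta_r)\subset B$, the number
\begin{equation}\label{eq-integer}
\mu_j(\Delta_r)-\int_{\p\Delta_r}d^c(\psi\circ\vp_j)
\end{equation}
is a relative Chern number, hence an integer. So $\mu_j(\Delta_{\lambda r_j})$ tends to an integer $k\le m$. Lemma \ref{lem-compact}(3) at an atom gives a bubble of mass at most $k$. Hence $k=m$, and the mass of $\{\lambda r_j<|z|<\rho_j\}$ tends to $0$. By Lemma \ref{lem-compact}(1), $\vp_j$ maps $\{2\lambda r_j\le|z|\le\rho_j/2\}$ into $B$, and \eqref{eq-integer} equals $m$ there. Integrating in $\log r^2$ gives $T\ge m\log(\rho_j/r_j)^2-C$. This contradicts \eqref{eq-extremal}.

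Therefore $\vp_j$ converges near $0$. The limit $\vp$ has $\ell=0$ and is not constant. In particular, $\dot\Psi$ is bounded below by a positive constant.

\emph{Step 3: Rigidity.} Call a sequence of holomorphic sections $\xi_j$ of $\vp_j^*TM$ \emph{decaying} if
$$\sup_j\int_{\Delta_{\rho_j}}|\xi_j|^2(1+|z|)^{\e-2}dA<\infty$$
for some $\e>0$. Such a sequence subconverges wherever $\vp_j$ converges. Let $\mu=\lim\mu_j$ on $\C$, and let $\Sigma$ be the set of its atoms of size at least $1$. In Lemma \ref{lem-OT} we can use the same $\sigma$ for all $j$, with $\e$ arbitrarily small. Take $z_0=0$, $r=1$ and $e^{-h}=\prod_{w\in\Sigma}|z-w|^{-\e/m}$. We get $n$ decaying sequences whose limits $s_1,\dots,s_n$ form a basis at $0$, and which are locally bounded in $L^2(e^{-h}dA)$.

We claim that if $\xi$ is a limit of a decaying sequence, $\beta\in\{0,-1\}$ and $\xi(0)+\beta\vp'(0)=0$, then
\begin{equation}\label{eq-rigid}
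\xi+\beta\vp'\in\C\cdot z\vp'.
\end{equation}
After adding small multiples of the $n$ sequences above, we may assume $\xi_j(0)+\beta\vp_j'(0)=0$. Let $A_j$ be the boundary-unitary frame on $\Delta_{\rho_j}$. By \eqref{eq-frame}, $(A_j^{-1}\xi_j)(\rho_j\,\cdot)$ tends to $0$ in $L^2(\Delta)$. So its Taylor polynomial $u_j$ of degree $m+1$ satisfies $\|u_j\|\to0$. On a fixed small disc about $z=0$, the density of $\mu_j$ is bounded. There $G_j\le G_j(0)+C$, and $\|A_j\|\le C\rho_j^m$ by \eqref{eq-extremal}. Hence $A_j(z)u_j(z/\rho_j)\to\xi$ near $0$.

Apply Theorem \ref{thm-max}(2) to $u_j$ and $\beta/\rho_j$. Its right hand side tends to $0$. Since $\Psi_2=\dot\Psi\ell_2-2l_j^{-3/2}|\ell_1|^2$ and $\ell_1$ is bounded, $\limsup\ell_2\le0$. In the variable $z$, the automorphisms $\mathsf m_{b_t}$ are translations up to $O(\rho_j^{-2})$. So the limit of $\ell_2$ is given by \eqref{eq-ell} for the variation $\xi+\beta\vp'$. This proves \eqref{eq-rigid}.

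\emph{Step 4: The limit is entire.} Let $s$ be the combination of the $s_i$ with $s(0)=\vp'(0)$. By \eqref{eq-rigid}, $s=(1+kz)\vp'$ for some $k\in\C$. Let $\Omega\ni0$ be the largest domain on which $\vp_j$ converges locally uniformly. By Fatou's lemma,
\begin{equation}\label{eq-finite}
\int_\Omega|1+kz|^2|\vp'|^2e^{-h}(1+|z|)^{2\e-2}dA<\infty.
\end{equation}
Almost every ray from $0$, and almost every circle about a given point, misses the atoms of $\mu$. By \eqref{eq-finite}, $\vp$ also has finite length on the intersection of $\Omega$ with any bounded part of it. By completeness and Lemma \ref{lem-compact}(1), such a curve cannot leave $\Omega$. So almost all these rays, and then almost all these circles, lie in $\Omega$. Lemma \ref{lem-compact}(4) now gives $\Omega=\C\setminus\Sigma$.

By \eqref{eq-finite} and the Cauchy-Schwarz inequality, $\vp$ has finite length on almost every short segment ending at a point $w\in\Sigma$ with $1+kw\ne0$. If $k\ne0$, the same holds at $\infty$. By Lemma \ref{lem-compact}(2), $\vp$ extends to the complement of one point in $\PP^1$, with mass at most $m-\#\Sigma$. By the choice of $m$, $\Sigma=\emptyset$. By Lemma \ref{lem-rational}, $\vp$ does not extend over $\infty$. It follows that $\vp$ is proper, that $k=0$, and that $z\vp'$ is not a limit of a decaying sequence. By \eqref{eq-rigid}, every such limit is then a constant combination of the $s_i$.

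Finally, apply Lemma \ref{lem-OT} to $\vp_j$ at any $z_0\in\C$, with $r=1$ and $h=0$. In the limit, each $v\in T_{\vp(z_0)}M$ is the value of a constant combination $s$ of the $s_i$ with $|s(0)|\le C_\e(1+|z_0|)^{1+3\e}|v|$. So the $s_i$ form a frame, and (2) holds.
\end{proof}

It remains to find the asymptotics of the frame. The statement is in the spirit of Cornalba-Griffiths \cite{CG}, and we give a direct proof.

\begin{proof}[Proof of Theorem \ref{thm-line}]
Let $\vp$ be as in Lemma \ref{lem-curve}, and let $|z_0|=r\to\infty$. The mass of $\Delta(z_0,r/2)$ is $o(1)$. By \eqref{eq-frame} on this disc and Lemma \ref{lem-curve}(1), $|\vp'|\le Ce^{G/2}$ on $\Delta(z_0,r/4)$. So $\int|\vp'|^4dA\le Cr^2$ there. Splitting the Green integral at distance $r^{-2}$ from its pole, we see that the Green potential of $\Delta(z_0,r/4)$ is $o(\log r)$. Thus this disc carries a holomorphic frame with $\|A^{\pm1}\|\le r^{o(1)}$.

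For a nonzero constant combination $p$ of the $s_i^*$, let $M_p(r)=\max_{|z|\le r}|p|$. The function $\log M_p$ is convex in $\log r$. Its limiting slope $a(p)$ is the mass of $dd^c\log|p|^2$, and $0<a(p)\le1$. We claim that, uniformly in $p$,
\begin{equation}\label{eq-well}
|p(z_0)|\ge r^{-o(1)}M_p(r).
\end{equation}
Since $a(p)\le1$, the mean of $\log|p|$ over $\p\Delta(z_0,r/8)$ is at least $\log M_p(r)-C$. Suppose $|p(z_0)|\le r^{-\delta}M_p(r)$ for a fixed $\delta>0$. The Schwarz lemma in the frame $A$ gives $|p|\le r^{-\delta+o(1)}M_p(r)$ on $\Delta(z_0,r^{1-\delta})$. By Jensen's formula, $dd^c\log|p|^2$ has mass at least $1-o(1)$ in $\Delta(z_0,r/8)$. It also has mass at least $\nu_\vp(\Delta)>0$ in $\Delta$. This contradiction proves \eqref{eq-well}.

The sets $\{p\ |\ a(p)\le a\}$ are subspaces. Change the $s_i$ by a constant matrix so that the $s_i^*$ are adapted to this filtration, and put $\alpha_i=a(s_i^*)$. Write $p=\sum_ap_a$, grouping the $s_i^*$ by the value $a$ of $\alpha_i$. By convexity and Dini's theorem, $M_{p_a}(r)=|p_a(0)|r^{a+o(1)}$ uniformly. Given $\delta>0$, there is $\vartheta\in[1-\delta,1]$ such that one of the numbers $|p_a(0)|r^{\vartheta a}$ exceeds all the others by a factor $r^{c\delta}$. Here $c>0$ depends only on the $\alpha_i$. Hence
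$$M_p(r)\ge M_p(r^\vartheta)\ge r^{-\delta-o(1)}\max_a|p_a(0)|r^a.$$
With \eqref{eq-well} and the triangle inequality, this gives
$$\Big|\sum c_is_i^*(z)\Big|=|z|^{o(1)}\max_i|c_i||z|^{\alpha_i},$$
which is dual to \eqref{eq-line}.
\end{proof}

\section{Tubular neighborhoods of lines}
In this section, we prove Theorem \ref{thm-tube}. A circle $|z|=r$ may have an image of length comparable to a positive power of $r$. So the implicit function theorem alone gives a tube that is too thin. The gain will come from \eqref{eq-CS}.

We use the following construction twice. For a holomorphic curve $\vp$ and a small fixed $r_1$, let
$$\mathcal T=\{(z,v)\ |\ v\in T_{\vp(z)}M,\ |v|<r_1\},$$
with the complex structure pulled back by $(z,v)\mapsto(z,\exp v)$. Let $A$ be a holomorphic frame along $\vp$, and cover the domain by discs with a partition of unity $\{\chi_k\}$. Over each disc, let $x^k$ be a holomorphic map from a neighborhood of the zero section to $\C^n$, vanishing on the zero section and with fiber differential $A^{-1}$ there. Then $x=\sum\chi_kx^k$ is a holomorphic coordinate on each fiber near $0$. Denote by $e(z,x)\in M$ the point with coordinate $x$. The curve $e(z,x(z))$ is holomorphic if and only if
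\begin{equation}\label{eq-dbar}
\p_{\bar z}x=a(z,x),\qquad a=\sum_k(\p_{\bar z}\chi_k)\,x^k.
\end{equation}
The function $a$ is holomorphic in $x$ and vanishes to second order at $x=0$. We write $\mathcal C$ for the Cauchy transform, so that $\p_{\bar z}\mathcal Cu=u$.

\begin{lem}\label{lem-local-tube}
There is $N$ such that the following holds when $L\ge\Lambda\ge\log L$ and $L$ is large. Let $\vp:\Delta_2\to M$ be holomorphic with $|\vp'|\le L$, and let $A$ be a holomorphic frame with $\|A^{\pm1}\|\le\Lambda$. Then there is a holomorphic map $F:\Delta\times\{w\in\C^n\ |\ |w|<\Lambda^{-N}\}\to M$ with
$$F(z,0)=\vp(z),\qquad\p_wF(z,0)=A(z),\qquad\|\p_wF\|\le\Lambda^N.$$
\end{lem}
\begin{proof}
We let $N$ increase from line to line. Cover $\overline\Delta$ by discs of radius $c/L$. Define $x^k$ from the charts of Lemma \ref{lem-chart}, by subtracting $\vp(z)$ and applying $A(z)^{-1}$. By Cauchy's estimates, $e(z,x)$ is defined for $|x|<\Lambda^{-N}$. There, $(\p_xe)^{\pm1}$ and the Christoffel symbols $\Gamma$ of $g$ in the coordinate $x$ are bounded by $\Lambda^N$. The $C^2$ norm of $a$ and the $C^{1/2}$ norm of $\Gamma$ are at most $L^N$.

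Consider, in $C(\overline\Delta)$, the equations
$$x=w+\mathcal C[a(\cdot,x)],\qquad V=I+\mathcal C[\p_xa(\cdot,x)V].$$
For $w=0$ they have the solution $x=0$, $V=I$. Suppose a solution has $\|V-I\|\le1/2$. Then $V$ extends holomorphically and invertibly outside $\Delta$. If $y=\mathcal C[\p_xa\,y]$, then $V^{-1}y$ is entire and vanishes at $\infty$, so $y=0$. The linearization is therefore invertible, $x$ depends holomorphically on $w$, and $V=\p_wx$. Such solutions are bounded by $L^N$ in $W^{1,4}$. So the solution continues along a segment $tw$, $0\le t\le1$, provided we can improve the bound to $\|V-I\|\le1/4$.

Let $\vp_t(z)=e(z,x(z))$ be the curves along this segment. They carry the holomorphic frames $B=\p_xe\cdot V$. With $\dot x=Vw$, we have
$$B^{-1}D_tB=Z+Y,\qquad Z=V^{-1}\dot V,\quad Y=V^{-1}\Gamma(\dot x)V.$$
Since $D_{\bar z}B=0$,
$$\p_{\bar z}(Z+Y)=Q:=B^{-1}R(\overline{\vp_t'},\dot\vp_t)B,\qquad|Q|\le\Lambda^N|w|\,\Ric(\vp_t')^{1/2},$$
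by \eqref{eq-CS}. Both $Z$ and $\mathcal CQ$ are holomorphic outside $\Delta$ and vanish at $\infty$. Hence $Z+Y-\mathcal CQ$ is the Cauchy integral of $Y|_{\p\Delta}$. Now $|Y|\le\Lambda^N|w|$ and $\|Y\|_{C^{1/4}}\le L^N|w|$. So this Cauchy integral is at most $C\Lambda^N|w|\log L$.

To estimate $\mathcal CQ$, note that $\Ric(\vp_t')=-\p_z\p_{\bar z}\log|\det B|^2$ and $\big|\log|\det B|\big|\le C\log\Lambda$. So the integral of $\Ric(\vp_t')$ over each Whitney square of $\Delta$ is at most $C\log\Lambda$. We claim that
$$\int_\Delta\frac{\Ric(\vp_t'(\zeta))^{1/2}}{|\zeta-z|}\,dA(\zeta)\le C(\log L)^2(\log\Lambda)^{1/2}.$$
Since $\|\vp_t'\|_{L^4}\le L^N$, the points within $L^{-4N}$ of $z$ or of $\p\Delta$ contribute $O(1)$. The other points lie in Whitney squares of $O(\log L)$ different sizes. By the Cauchy-Schwarz inequality on each square, the squares of one size contribute at most $C(\log L)(\log\Lambda)^{1/2}$. This proves the claim.

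As $\log L\le\Lambda$, we obtain $|Z|\le\Lambda^N|w|$. So $\|V-I\|\le1/4$ for $|w|<\Lambda^{-N-1}$, and we can take $F(z,w)=e(z,x(z))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tube}]
Cover $\{|z|\ge\rho\}$ by discs $\Delta(z_k,|z_k|/8)$ with bounded overlap and $|d\chi_k|\le C/|z|$. Rescale each to $\Delta$. Apply Lemma \ref{lem-local-tube} to the frame $(|z_k|^{\alpha_i}s_i)$, with $L=|z_k|^2$ and $\Lambda$ a very small power of $|z_k|$. Lift the resulting maps to $\mathcal T$, invert them near the zero section, and multiply the $i$-th component by $|z_k|^{\alpha_i}$. This gives maps $x^k$ for the frame $(s_i)$, which we patch as above.

The map $e(z,x)$ is then defined for $\|x\|_z<|z|^{-\eta/4}$, and satisfies \eqref{eq-tube} with $\eta/4$ in place of $\eta$. In \eqref{eq-dbar} we now have $|a_i|\le C|z|^{\alpha_i-1}$. Hence
\begin{equation}\label{eq-aJ}
a_i=\sum_{|J|\ge2}a_{i,J}(z)x^J,\qquad|a_{i,J}|\le C|z|^{\alpha_i-1-\sum_kJ_k\alpha_k+\eta|J|/4}.
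\end{equation}

Put $\beta_i=\alpha_i-\eta$. For a power series $u=\sum_Iu_I(z)f^I$ with continuous coefficients, let
$$[u]_\gamma=\sum_I\sup_{|z|\ge\rho}|u_I(z)|\,|z|^{\sum_kI_k\beta_k-\gamma}.$$
Then $[uv]_{\gamma+\gamma'}\le[u]_\gamma[v]_{\gamma'}$ and $[f_i]_{\beta_i}=1$. If $[u_i]_{\beta_i}\le1$ for all $i$, then \eqref{eq-aJ} gives
$$[a_i(z,f+u)]_{\beta_i-1-\eta/4}\le C\sum_{|J|\ge2}2^{|J|}\rho^{(5-3|J|)\eta/4},$$
which tends to $0$ as $\rho\to\infty$. The same holds for the Lipschitz constant in $u$.

Next, let $\gamma\in\mathbb R$ and $|b(z)|\le|z|^{\gamma-1-\eta/4}$ on $|z|\ge\rho$. Choose $\gamma'\in[\gamma-\eta/4,\gamma]$ at distance at least $\eta/8$ from $\mathbb Z$, and let $k=\lceil\gamma'\rceil$. Then $z^k\mathcal C[z^{-k}b]$ solves $\p_{\bar z}u=b$ and is at most $C_\eta|z|^\gamma$, with $C_\eta$ independent of $\gamma$ and $\rho$. Applied to each coefficient, this gives a bounded right inverse of $\p_{\bar z}$ from $[\cdot]_{\beta_i-1-\eta/4}$ to $[\cdot]_{\beta_i}$.

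For large $\rho$, the contraction principle now gives a solution $x=f+u(z,f)$ of \eqref{eq-dbar} with $u=O(|f|^2)$ and $[u_i]_{\beta_i}$ small. The map $e(z,f+u(z,f))$ is holomorphic. By Cauchy's estimates, it satisfies \eqref{eq-tube} for $\|f\|_z<\frac12|z|^{-\eta}$. Carrying out the construction with $\eta/2$ in place of $\eta$ completes the proof.
\end{proof}

\section{Asymptotic curves and uniformization}
In this section, we prove Theorem \ref{thm-main}. Fix a line $\vp$. An \emph{asymptotic curve} is a holomorphic map $\psi:\C\to M$ with the same mass as $\vp$, together with a germ at $\infty$ of a continuous field $v$ such that
$$\psi(z)=\exp_{\vp(z)}v(z),\qquad|v|=O(|z|^{-\delta})\ \text{ for some }\delta>0.$$
If $\eta$ is small, \eqref{eq-tube} lets us lift these short geodesics and write
$$\psi(z)=F_\eta(z,h(z)),\qquad\|h\|_z=O(|z|^{\eta-\delta}).$$
Since $\alpha_i\le1$, we have $h=o(|z|)$. So $h$ is holomorphic at $\infty$. It follows that every $\delta<\alpha$ is allowed, and then every $\eta<\alpha/3$.

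Extend $\psi^*TM$ to a bundle $\mathcal N_\psi$ on $\PP^1$ by the frame $\p_fF_\eta(z,h(z))$. By the same argument, a holomorphic section $s$ of $\psi^*TM$ is regular at $\infty$ if and only if
\begin{equation}\label{eq-decay}
\int_{|z|\gg1}|s|^2|z|^{\e-2}dA<\infty\quad\text{for some }\e>0.
\end{equation}
Likewise, the changes of coordinates between different $F_\eta$ extend holomorphically over $z=\infty$. So $\mathcal N_\psi$, and the manifold structure below, do not depend on $\eta$.

\begin{lem}\label{lem-moduli}
Each $\mathcal N_\psi$ is trivial. The asymptotic curves form a complex manifold of dimension $n$, on which $\psi\mapsto\psi(0)$ and $\psi\mapsto h(\infty)$ are local biholomorphisms. The group $\C$ acts on it holomorphically by $\psi\mapsto\psi(\cdot+b)$.
\end{lem}
\begin{proof}
Since $\eta$ is arbitrarily small, the determinant of a frame of $\mathcal N_\psi$ at $\infty$ has norm $|z|^{-\sum\alpha_i+o(1)}$. By Jensen's formula, $\deg\mathcal N_\psi=\mu_\psi(\C)-\sum\alpha_i$. This is zero, because $\mu_\vp(\C)=\sum\alpha_i$ by \eqref{eq-line}. If $\mathcal N_\psi$ were not trivial, its dual would have a section $p\ne0$ vanishing at $\infty$. Then $|p|\le|z|^{o(1)}$, so $\log|p|$ would be constant. This contradicts \eqref{eq-basic}.

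Use $F_\eta$ to glue a neighborhood of the graph of $\psi$ over a large disc to a neighborhood of the graph of $h$ over the complementary disc in $\PP^1$. We obtain a complex manifold containing a rational curve with trivial normal bundle $\mathcal N_\psi$. Since $H^1(\mathcal N_\psi)=0$, Kodaira's theorem \cite{Ko} shows that the nearby curves form a manifold with tangent space $H^0(\mathcal N_\psi)$. They are asymptotic curves, by the degree formula. These families are the charts. The evaluation maps are local biholomorphisms because $\mathcal N_\psi$ is trivial. Finally, $|\vp'|\le|z|^{-\alpha+o(1)}$, so translates of asymptotic curves are again asymptotic, with the germ $v$ obtained by continuation.
\end{proof}

Let $\mathcal M$ be the connected component of $\vp$ in this manifold.

\begin{lem}\label{lem-cover}
The map $\mathcal M\to M$, $\psi\mapsto\psi(0)$, is a covering.
\end{lem}
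\begin{proof}
It suffices to lift any piecewise smooth path $x(t)$, $0\le t\le1$, starting from $\vp(0)$. Suppose the lift $\psi_t$ with $\psi_0=\vp$ exists for $t<t_1$. Then $\xi_t=\p_t\psi_t$ is the unique section with $\xi_t(0)=x'(t)$ that satisfies \eqref{eq-decay}. So it coincides with the sections given by Lemma \ref{lem-OT} below.

By Lemma \ref{lem-compact}(1), there is $\e\in(0,1/4)$, independent of $r$, such that $\nu_{\psi_t}(\Delta_{2r})\ge3\e$ whenever ${\rm diam}\,\psi_t(\overline\Delta_r)\ge1$. As long as this holds, take $\sigma$ supported in $\Delta_{2r}$. Note that $\int_{\Delta_r}e^{U(0)-U}dA\le Cr^2$. By \eqref{eq-OT} and the Cauchy-Schwarz inequality, the average of $|\xi_t|$ over $\Delta_r$ is bounded independently of $r$. So is the average distance from $\psi_t$ to $\vp$. Since $\vp$ is proper, we can fix $r$ so large that the diameter then stays at least $2$. Hence the condition holds for all $t<t_1$.

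For $|w|\ge8r$, use \eqref{eq-OT} again, now with the additional factor $|z-w|^{-\e}$ as the subharmonic weight. For $\delta\le1/2$ we get
\begin{equation}\label{eq-Morrey}
\int_{\Delta(w,\delta|w|)}|\xi_t|^2dA\le C\delta^\e|w|^{2-2\e}.
\end{equation}
Take $\eta<\min(\e,\alpha)/3$ and $\rho$ large. We claim that $\psi_t=F_\eta(z,h_t)$ on $|z|>(1+t)\rho$, with $\|h_t\|_z\le\frac12|z|^{-\eta}$. Suppose this holds up to time $t$, and let $t'<t$ and $|w|>(1+t)\rho$. Then $\dot h_{t'}$ is holomorphic on $\Delta(w,\delta|w|)$ for $\delta=(t-t')/2$. By \eqref{eq-tube}, \eqref{eq-Morrey} and the mean value inequality,
$$\|\dot h_{t'}(w)\|_w\le C|w|^{\eta-\e}(t-t')^{\e/2-1}.$$
This is integrable in $t'$. So $\|h_t(w)\|_w\le C|w|^{\eta-\e}\le\frac14|w|^{-\eta}$, and the claim follows by continuity.

Thus, along a sequence $t\to t_1$, $h_t$ converges uniformly on $3\rho\le|z|\le\infty$. By Lemma \ref{lem-compact}(4), we may assume that $\psi_t$ converges off a finite set of atoms. The limit is unbounded, hence nonconstant. Suppose $w$ is one of these atoms. Apply Lemma \ref{lem-OT} at a point $z_0$ near which $\psi_t$ converges, with a fixed $\sigma$ of small mass $2\e'$, the factor $|z-w|^{-\e'}$, and $v=\psi_t'(z_0)$. The section obtained is $\psi_t'$ itself, because $\psi_t'$ is tangent to the action of $\C$ and so lies in $H^0(\mathcal N_{\psi_t})$. Hence $\mu_{\psi_t}(\Delta(w,\delta))\le C\delta^{\e'}$, and $w$ is not an atom.

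So $\psi_t$ converges on $\C$. The limit has $\deg\mathcal N=0$ by continuity, and is an accumulation point of the lift in $\mathcal M$. Therefore the lift extends to $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $\eta<\alpha/10$. By Lemma \ref{lem-cover}, $M$ and $\mathcal M$ have the same universal cover $\tilde M$. Let $o\in\tilde M$ lie over $\vp$. The map $\psi\mapsto h(\infty)$ induces a local biholomorphism
$$c:\tilde M\to\C^n,\qquad c(o)=0.$$
The translations lift to a holomorphic flow $\Phi_z$ on $\tilde M$. The orbit $z\mapsto\Phi_z(x)$ projects to the asymptotic curve corresponding to $x$. Lift $F_\eta$ to $\tilde F:\mathcal U_\eta\to\tilde M$ with $\tilde F(z,0)=\Phi_z(o)$, and put
$$\Theta(z,f)=\Phi_{-z}(\tilde F(z,f)).$$

For $x$ near $o$, we have $\Theta(z,h_x(z))=x$. Moreover, $(1/z,x)\mapsto(1/z,h_x(z))$ is a local biholomorphism at $(0,o)$. Hence, for small $f$, the map $c\circ\Theta$ extends holomorphically over $z=\infty$ with value $f$. Since $\alpha_i>\eta$, for any ball $B\subset\C^n$ about $0$ the domain $\mathcal U_\eta$ contains a product $\{|z|>\rho_B\}\times2B$. The Laurent coefficients of $c\circ\Theta$ in $z$ are holomorphic in $f$. By the identity theorem,
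\begin{equation}\label{eq-id}
c(\Theta(z,f))\to f\quad\text{as }z\to\infty,\text{ locally uniformly on }\C^n.
\end{equation}
Also $\Theta(z,0)=o$. For large $z$, inverting $c\circ\Theta(z,\cdot)$ therefore gives a holomorphic section of $c$ over $B$ through $o$. These sections agree with each other, and define a section over $\C^n$. Its image is open and closed. So $c$ is a biholomorphism.

It remains to show that $\pi_1(M)$ is trivial. We use $L^2$ sections on $\tilde M$, an idea familiar from the compact case (see \cite{Ta}). Let $\mathscr H$ be the space of holomorphic sections of $(\det T\tilde M)^k$ that are square integrable for $g$. Since $\tilde M$ is Stein and $\Ric>0$, H\"ormander's estimate gives $\mathscr H\ne0$ for large $k$. Fix such a $k$. We show that $\dim\mathscr H<\infty$.

For large $z$, the map $\tilde F(z,\cdot)$ has multiplicity at most $|z|^C$ on $W_z=\{\|f\|_z<|z|^{-\alpha/2}\}$. Indeed, suppose $q$ points of $W_z$ have the same image. By \eqref{eq-tube} and path lifting, there are $q$ distinct maps $\lambda_i:W_z\to\{\|f\|_z<|z|^{-\eta}\}$ with $\tilde F(z,\lambda_i(f))=\tilde F(z,f)$. By \eqref{eq-id}, $\tilde F(z,\cdot)$ is injective on the unit ball. So the images of that ball under the $\lambda_i$ are disjoint. Each has volume at least $|z|^{-C}$, which bounds $q$.

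Write a section in $\mathscr H$ as $H(z,f)(\det\p_f\tilde F)^k$ on $\mathcal U_\eta$. By the multiplicity bound and the mean value inequality, $H=O(|z|^N)$ on $|f|<\frac12|z|^{\alpha/2}$, with $N$ independent of the section. So the expansion $H=\sum H_{I,j}f^Iz^j$ only has terms with $j+\alpha|I|/2\le N$. Finitely many of these have $j\ge0$. If their coefficients vanish, then along each asymptotic curve $\psi$ near $\vp$ we get a section of the trivial bundle $(\det\mathcal N_\psi)^k$ that vanishes at $\infty$. The original section is then zero on an open set, hence everywhere. Thus $\dim\mathscr H<\infty$.

The Bergman function of $\mathscr H$ is invariant under $\pi_1(M)$, and its integral $\dim\mathscr H$ is finite and positive. So $\pi_1(M)$ is finite. A nontrivial finite group cannot act freely on $\C^n$. Hence $M=\tilde M$ is biholomorphic to $\C^n$.
\end{proof}

\begin{thebibliography}{99}
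\bibitem{An} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem{BS} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein-Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
\bibitem{BR} B. Berndtsson and J.-P. Rosay, \emph{Quasi-isometric vector bundles and bounded factorization of holomorphic matrices}, Ann. Inst. Fourier 53 (2003).
\bibitem{Bi} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).
\bibitem{CT} A. Chau and L.-F. Tam, \emph{On the complex structure of K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 73 (2006).
\bibitem{CG} M. Cornalba and P. Griffiths, \emph{Analytic cycles and vector bundles on non-compact algebraic varieties}, Invent. Math. 28 (1975).
\bibitem{DPS} V. Datar, V. P. Pingali and H. Seshadri, \emph{Uniformisation of complete K\"ahler surfaces with positive sectional curvature}, arXiv:2604.11220.
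\bibitem{De} J.-P. Demailly, \emph{On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem}, in Complex Analysis and Geometry, Progr. Math. 188, Birkh\"auser, 2000.
\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, \emph{Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.
\bibitem{Fo} F. Forstneri\v c, \emph{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).
\bibitem{Ko} K. Kodaira, \emph{A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. 75 (1962).
\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{Chern-Ricci flows on noncompact complex manifolds}, J. Differential Geom. 115 (2020).
\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang and X. Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.
\bibitem{Liu} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. 165 (2016).
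\bibitem{Liu-Uni} G. Liu, \emph{On Yau's uniformization conjecture}, Camb. J. Math. 7 (2019).
\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic Curves and Symplectic Topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).
\bibitem{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987).
\bibitem{OA1} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, September 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.
\bibitem{SY} Y.-T. Siu and S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980).
\bibitem{Ta} S. Takayama, \emph{Simple connectedness of weak Fano varieties}, J. Algebraic Geom. 9 (2000).
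\bibitem{Us} Y. Ustinovskiy, \emph{Hermitian curvature flow on complex homogeneous manifolds}, arXiv:1706.07023.
\bibitem{WM} N. Wiener and P. Masani, \emph{The prediction theory of multivariate stochastic processes, I}, Acta Math. 98 (1957).
\bibitem{YZ} C. Yu and C. Zhang, \emph{Three circle theorem on almost Hermitian manifolds and applications}, arXiv preprint, October 2021.
\end{thebibliography}
\end{document}
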